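\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algorithmic}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\load}{\mathsf{load}}
\newcommand{\exit}{\mathsf{exit}}
\newcommand{\eps}{\epsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\prob}[1]{\textsf{#1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\title{Quota and Budget Network Design\\ on Node-weighted Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give deterministic polynomial-time approximation schemes (PTASs) for \prob{Quota Steiner Tree}, which includes \prob{$k$-MST}, and for \prob{Budgeted Steiner Tree}, on planar graphs with costs on both vertices and edges. The quota is always met and the budget is never exceeded. The best ratio previously known for node-weighted planar \prob{$k$-MST} was $4+\eps$; the recent PTAS of Le is for edge costs. For the budgeted problem our scheme appears to be the first even with unit vertex costs, where the task is to find a heaviest connected subgraph on at most $k$ vertices. Both results follow from one structural theorem. For an $\eps$ fraction of its cost, any solution can be enlarged so that it decomposes recursively along separators from a fixed family of polynomial size.
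\end{abstract}

\section{Introduction}

A network designer who cannot serve every customer has three standard options~\cite{JMP00}. She can pay a penalty for each customer left out, meet a revenue quota as cheaply as possible, or earn as much as possible within a budget. The corresponding problems are \prob{Prize-Collecting Steiner Tree}, \prob{Quota Steiner Tree} and \prob{Budgeted Steiner Tree}. With unit prizes the second is \prob{$k$-MST}, which asks for a cheapest tree on at least $k$ vertices. In the \emph{node-weighted} versions, the vertices of the tree must be paid for as well. A vertex is paid for once, whatever its degree, so vertex costs cannot be simulated by edge costs.

On planar graphs with edge costs, the penalty version has a PTAS, due to Bateni, Hajiaghayi and Marx~\cite{BHM10} and to Chekuri, Ene and Korula~\cite{CEK10}. The reduction of~\cite{BHM10} rests on an accounting of \emph{moats}. A solution pays for each moat it crosses, and these payments finance two simplifications: some prizes are given up, and some extra connections are bought. What remains separates into clusters, each of which can be reduced to bounded treewidth for a further $\eps$ fraction of the optimum.

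That reduction has to compute a subgraph of cost $O(\OPT)$ containing a near-optimal solution. With a quota or a budget there may be a huge number of plausible places for the solution, and no way of computing such a subgraph is known. For planar \prob{$k$-MST} with edge costs, quasi-polynomial schemes came first~\cite{C22,CLPP23}. Very recently Le~\cite{Le26} obtained a randomized PTAS, also for minor-free graphs, by embedding the metric into treewidth $O(\log n/\eps)$. This leaves two problems open. A metric embedding does not represent vertex costs, and for node-weighted planar \prob{$k$-MST} the best ratio is the $4+\eps$ of Byrka, Lewandowski and Spoerhase~\cite{BLS18}. Moreover, the error of an embedding is proportional to the whole cost of the solution, so it leads to an overrun of the budget even with edge costs.

In this paper we settle both problems. Our accounting resembles that of~\cite{BHM10}, but applies to the unknown optimum instead of a computed subgraph. The moats crossed by the optimum pay for connections that give it small separators. We show that these separators can always be taken from a polynomial family that does not depend on the optimum, so a dynamic program can try them all.

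\textbf{Related work.}
In general graphs with edge costs, \prob{$k$-MST} has a $2$-approximation~\cite{Garg05}, and the unrooted budgeted problem has a constant-factor approximation~\cite{JMP00}. With vertex costs, even \prob{Steiner Tree} is as hard as \prob{Set Cover}~\cite{KR95}. Logarithmic ratios are known for the quota and budgeted problems, in the rooted budgeted case at the price of exceeding the budget~\cite{MR07,BHL18}. The study of node-weighted planar instances began with the constant-factor algorithm of Demaine, Hajiaghayi and Klein~\cite{DHK14} for \prob{Steiner Tree}. It continued with the ratio $2.4$ for that problem~\cite{BY12} and a ratio below $3$ for its prize-collecting version~\cite{BLM16}. In the Euclidean plane, \prob{$k$-MST} has a PTAS~\cite{Arora98,Mitchell99}, and so does \prob{Orienteering}, the path analogue of the budgeted problem~\cite{CH08}.

\paragraph{Remark}
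We borrow the following ideas. Buying only the ``dark'' part of a cut is Mitchell's guillotine method~\cite{Mitchell99}. Reaching the boundary of a region along free horizontal fences comes from work on independent sets of rectangles~\cite{Mitchell21,GKMMPW22}. Balancing the boundary of a disk by Sperner's lemma comes from~\cite{PS21,DJMMUW20}. Measuring error against the excess over a shortest path is due to Blum et al.~\cite{BCKLMM07}, and Chen and Har-Peled~\cite{CH08} pay for such an error by sacrificing one piece of the optimum. What is new is a guillotine theorem for planar graphs with vertex costs, and the clustering of Section~\ref{sec:budget}.

\section{Contributions}

An instance consists of an $n$-vertex planar graph $G=(V,E)$, a root $r$, and nonnegative rational \emph{costs} $c(v)$ and \emph{prizes} $\pi(v)$. A \emph{solution} is a set $S\ni r$ such that $G[S]$ is connected. \prob{Quota Steiner Tree} asks to minimize $c(S)$ subject to $\pi(S)\ge Q$. \prob{Budgeted Steiner Tree} asks to maximize $\pi(S)$ subject to $c(S)\le B$. Edge costs are covered by subdividing the edges, and the unrooted versions by trying every root. We assume that the instance is feasible and that $0<\eps\le1$. Running times count arithmetic operations. The standard facts that we use are listed in Appendix~\ref{app:facts}.

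\begin{theorem}\label{thm:quota}
Node-weighted \prob{Quota Steiner Tree} on planar graphs has a deterministic $(1+\eps)$-approximation algorithm with running time $n^{O(1/\eps)}$.
\end{theorem}

In particular, node-weighted \prob{$k$-MST} has a PTAS on planar graphs.

Section~\ref{sec:reduce} contains the proof. We grow moats around one vertex. Walking along a moat is harmless as long as we meet few vertices of the optimum. A shortest path running across the moats may meet the optimum many times, but once it is bought it behaves like a single vertex. We buy such a path only where each moat it crosses has many vertices of the optimum on both sides. The purchase then releases a potential much larger than its price. Sperner's lemma shows that these two kinds of move suffice to split any region in a balanced way.

\begin{theorem}\label{thm:budget}
For node-weighted \prob{Budgeted Steiner Tree} on planar graphs, a deterministic algorithm finds in time $n^{O(1/\eps^2)}$ a solution of cost at most $B$ and prize at least $(1-\eps)\OPT$.
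\end{theorem}

This does not follow from Theorem~\ref{thm:quota}. When the optimum consists mostly of a few long paths, giving up a small share of its prize may save almost nothing, and then even a tiny relative error in cost is fatal. In Section~\ref{sec:budget} the order of steps resembles that of~\cite{BHM10}: we first give up some prizes, and then split the rest into clusters that can be solved independently. The total error over all clusters is at most the amount saved in the first step.

Our proofs use planarity directly. We leave open whether the two theorems hold for minor-free graphs, and whether the exponent of $n$ can be made independent of $\eps$.

\section{Reduction to solutions of bounded width}\label{sec:reduce}

In this section $G$ is a simple triangulation of the sphere, which is no loss of generality (Fact~\ref{fact:tri}). Fix a vertex $a$, the \emph{center}, and a face $f_0$ incident with it.

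\paragraph{Moats}
The \emph{height} $h(v)$ is the least cost of a path from $a$ to $v$, not counting $c(a)$. Fix a tree of such paths, and let $p(v)$ be the parent of $v\neq a$. Then $p(v)$ has the least height among the neighbors of $v$, and the interval $I(v):=(h(p(v)),h(v)]$ has length $c(v)$. For $t>0$ the ball $A_t:=\{v:h(v)<t\}$ is connected and contains $a$. The \emph{moat at $t$} consists of the vertices outside $A_t$ with a neighbor in $A_t$. Equivalently, it consists of the vertices $v\ne a$ with $t\in I(v)$.

Let $\nu_S(t)$ be the number of vertices of $S$ in the moat at $t$. For an integer $\kappa\ge0$ put
\[
\load^a_\kappa(S):=\int_0^\infty\bigl(\nu_S(t)-\kappa\bigr)^+\,dt,
\qquad\text{where } x^+:=\max(x,0).
\]
Thus $\load^a_0(S)=c(S\setminus\{a\})$. This identity plays the role of the moat-charging lemma of~\cite{BHM10}.

\paragraph{Pockets and rims}
A \emph{pocket} is a component of $G-A_t$ for some $t>0$. Any two pockets are nested or disjoint, and a pocket that contains a vertex also contains its children.

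For a pocket $C$, both $C$ and $V\setminus C$ are connected. By Fact~\ref{fact:bond}, the edges leaving $C$ therefore have a cyclic order in which consecutive edges share a triangle. The \emph{rim} of $C$ is the cyclic sequence of their endpoints in $C$. A vertex may be an entry of the rim several times, and consecutive entries are equal or adjacent. If $C$ is a component of $G-A_t$, the entries are exactly the vertices of $C$ in the moat at $t$. Their parents lie outside $C$.

\paragraph{Segments and width}
For every stretch of consecutive entries of a rim, at most one full turn long, fix a path that joins its first and last entries and uses only vertices of the stretch. A \emph{segment} is a subpath of one of these paths, or of a tree path from a vertex to $a$. Single vertices are segments. There are $n^{O(1)}$ segments, and they can be listed in polynomial time.

A \emph{disk} is the closed region bounded by a cycle of $G$, on the side that does not contain $f_0$. Let $D_0$ be the disk formed by all faces other than $f_0$. A \emph{chord} of a disk is a path that joins two boundary vertices and otherwise runs in the interior; it splits the disk into two disks. A segment is \emph{pure} for a set $S$ if it is contained in $S$ or disjoint from $S$.

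We say that $S$ has \emph{width at most $M$} if $D_0$ can be split recursively by chords, down to single faces, so that the boundary of every disk that occurs can be cut, by deleting edges, into at most $M$ segments that are pure for $S$.

\medskip
The proof of Theorem~\ref{thm:quota} has two steps:
\begin{enumerate}
\item We enlarge the optimum to a set of bounded width.
\item We optimize over all sets of bounded width.
\end{enumerate}
We state both in the stronger form needed for Section~\ref{sec:budget}. The first is proved in Sections~\ref{sec:pot}--\ref{sec:split}.

\begin{theorem}\label{thm:structure}
Let $S\subseteq V$, and let $\kappa\ge0$ and $m\ge\max(1,4\kappa)$ be integers. There is a set $S'\supseteq S$ such that
\begin{enumerate}
\item $S'$ has width at most $24m+48$;
\item every component of $G[S']$ meets $S$; and
\item $c(S'\setminus S)\le\frac8m\load^a_\kappa(S)$.
\end{enumerate}
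\end{theorem}

The second step is a dynamic program, given in Appendix~\ref{app:dp}. Given $M$ and a nonempty set $K$ of \emph{terminals}, call $S$ \emph{admissible} if it contains $K$, has width at most $M$, and every component of $G[S]$ meets $K$.

\begin{theorem}\label{thm:dp}
Suppose that all costs, or all prizes, are integers between $0$ and $U$. In time $n^{O(M+|K|)}(U+1)^{O(1)}$ we can compute a list of at most $n^{|K|}(nU+1)$ admissible sets with the following property. For every admissible $S$, some listed set $R$ connects the same pairs of terminals as $S$ and has $c(R)\le c(S)$ and $\pi(R)\ge\pi(S)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:quota}]
Let $T$ be an optimal solution, and guess the largest cost $\gamma$ of a vertex of $T$. If $\gamma=0$, return the component of $r$ among the vertices of cost zero. Otherwise triangulate the graph, and \emph{forbid} the new vertices and all vertices of cost above $\gamma$. The new vertices get prize zero. Give each allowed vertex the cost $c'(v):=\lceil nc(v)/(\eps\gamma)\rceil$. Let $\Lambda$ be the sum of these costs, and give each forbidden vertex the cost $2\Lambda+1$.

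Apply Theorem~\ref{thm:structure} to $T$ with costs $c'$, center $r$, $\kappa=0$ and $m=\lceil8/\eps\rceil$. It gives a connected set of width at most $24m+48$, prize at least $Q$, and $c'$-cost at most $(1+\eps)c'(T)$. Theorem~\ref{thm:dp} with $K=\{r\}$ therefore finds a solution $R$ with $\pi(R)\ge Q$ and $c'(R)\le(1+\eps)c'(T)\le2\Lambda$. So $R$ has no forbidden vertex, and
\[
c(R)\le\frac{\eps\gamma}{n}\,c'(R)\le(1+\eps)\bigl(c(T)+\eps\gamma\bigr)\le(1+\eps)^2\,\OPT .
\]
Rescaling $\eps$ completes the proof.
\end{proof}

\subsection{The potential of the moats}\label{sec:pot}

Fix $S$, $\kappa$ and $m$ as in Theorem~\ref{thm:structure}. For a sequence $\alpha$ of vertices, erase the entries outside $S$, and let $N(\alpha)$ be the number of consecutive pairs of distinct entries in what remains. For a whole rim we count cyclically. If $N(\alpha)<m$, then $\alpha$ contains at most $m$ distinct vertices of $S$.

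Counting changes rather than occurrences is what handles vertex costs. One vertex may occur on a rim very often, yet the following bound holds.

\begin{lemma}\label{lem:ds}
If a rim $\rho$ contains $s$ distinct vertices of $S$, then $N(\rho)\le2s$.
\end{lemma}
\begin{proof}
The edges that define $\rho$ cross a simple closed curve in the order of $\rho$, and the pocket lies on one side of this curve. Two entries equal to $u$ give a path on that side, made of two half-edges meeting at $u$, that joins two points of the curve. The paths obtained from distinct vertices $u$ and $v$ are disjoint, so their ends do not alternate on the curve. Hence $\rho$ has no subsequence $u,v,u,v$.

Now cut $\rho$ anywhere, erase the entries outside $S$, and merge equal consecutive entries. By Fact~\ref{fact:ds}, at most $2s$ entries remain, and $N(\rho)$ is at most their number.
\end{proof}

Let $F$ be a set of vertices; later it will be the set of vertices on the boundaries drawn so far. A rim is \emph{intact} if it has no entry in $F$. Removing the entries in $F$ breaks every other rim into linear sequences, called \emph{arcs}. We assign potentials as follows:
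\begin{itemize}
\item an arc $\alpha$ has potential $(N(\alpha)-m)^+$;
\item an intact rim $\rho$ has potential $N(\rho)$ if $N(\rho)\ge m$, and $0$ otherwise.
\end{itemize}
Let $\Phi_t(F)$ be the total potential on the rims of the components of $G-A_t$, and let $\Phi(F):=\int_0^\infty\Phi_t(F)\,dt$.

A pocket is \emph{light} if its rim $\rho$ is intact and $N(\rho)<m$. Consider a vertex $v\notin F$ that lies in no light pocket. It is \emph{lit} if some arc can be written as $\alpha_1v\alpha_2$ with $N(\alpha_1)<m$ or $N(\alpha_2)<m$. Otherwise it is \emph{dark}.

\begin{lemma}\label{lem:pot}
The potential has the following properties.
\begin{enumerate}
\item $\Phi(\emptyset)\le4\,\load^a_\kappa(S)$.
\item $\Phi_t(F)$ does not increase when $F$ grows.
\item If $v$ is dark and $t\in I(v)$, then $\Phi_t(F\cup\{v\})\le\Phi_t(F)-m$.
\end{enumerate}
\end{lemma}
\begin{proof}
The rims of distinct components of $G-A_t$ are vertex-disjoint subsets of the moat at $t$. By Lemma~\ref{lem:ds}, $\Phi_t(\emptyset)\le2\nu_S(t)$, and $\Phi_t(\emptyset)=0$ unless $\nu_S(t)\ge m/2\ge2\kappa$. In that case $\nu_S(t)\le2(\nu_S(t)-\kappa)$. Integrating gives the first claim.

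For the other two, remove entries one at a time. Removing an entry of an intact rim $\rho$ leaves an arc $\alpha$ with $N(\alpha)\le N(\rho)$. The potential does not increase, and it drops by at least $m$ if $N(\rho)\ge m$. Removing the entry $v$ from an arc $\alpha=\alpha_1v\alpha_2$ leaves two arcs with $N(\alpha_1)+N(\alpha_2)\le N(\alpha)$. Again the potential does not increase, and it drops by at least $m$ if $N(\alpha_1),N(\alpha_2)\ge m$.

Finally, if $t\in I(v)$, then $v$ is an entry of the rim of its component of $G-A_t$. If $v$ is dark, removing this entry is one of the two cases with a drop of $m$.
\end{proof}

\subsection{Finding a chord}\label{sec:chord}

Call a segment \emph{dark} if it is a subpath of a tree path to $a$ and all its vertices are dark. Call a segment \emph{sparse} if it has at most $m+1$ vertices of $S$.

\begin{lemma}\label{lem:chord}
Let $F$ be connected and contain $a$. Let $D$ be a disk whose boundary vertices are in $F$ and whose interior vertices are not. Divide the boundary of $D$ into three nonempty vertex-disjoint paths.

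Then there are vertices $x_1,x_2,x_3$, one on each path, such that any two of them are joined by a path $P$ in $D$ with the following property. The inner vertices of $P$ are interior to $D$, and they can be cut into at most two dark segments and at most four sparse segments.
\end{lemma}
\begin{proof}
A light pocket $C$ is disjoint from $F$. Indeed, $F$ is connected, contains $a\notin C$, and avoids every vertex of $C$ with a neighbor outside $C$. Hence a light pocket that meets $D$ lies in its interior. The maximal light pockets are pairwise disjoint. For each such pocket $C$, fix an entry $x_C$ of its rim.

To each vertex $v$ of $D$ we assign a boundary vertex $\exit(v)$. We also assign a walk from $v$ to $\exit(v)$, the \emph{leg} of $v$, unless $v$ lies in a maximal light pocket and is not on its rim.
\begin{enumerate}
\item If $v$ is on the boundary, then $\exit(v)=v$ and the leg is trivial.
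\item If $v$ is lit, take a side $\alpha_i$ of an arc with $N(\alpha_i)<m$. The leg follows the path fixed for the stretch formed by $v$ and $\alpha_i$. It then steps to the next entry of the rim, which is in $F$, and this entry is $\exit(v)$.
\item If $v$ is dark, then $\exit(v)=\exit(p(v))$. The leg steps to $p(v)$ and continues with the leg of $p(v)$.
\item If $v$ lies in a maximal light pocket $C$, then $\exit(v)=\exit(p(x_C))$. When $v$ is on the rim, the leg follows the path fixed for a stretch from $v$ to $x_C$, steps to $p(x_C)$, and continues with the leg of $p(x_C)$.
\end{enumerate}

In cases 3 and 4 the parent is a neighbor of an interior vertex, so it lies in $D$. It lies in no light pocket. Such a pocket would also contain the child, which contradicts the darkness of $v$ in case 3 and the maximality of $C$ in case 4. Thus case 4 can occur only at the start of a leg. Case 3 moves towards $a$, which is not interior, so the definition terminates.

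All vertices of a leg but the last avoid $F$, and are therefore interior. The last one is on the boundary. Without its last vertex, a leg consists of a sparse segment, a dark segment and another sparse segment, any of which may be absent.

Color each vertex $v$ of $D$ by the boundary path that contains $\exit(v)$. By Fact~\ref{fact:sperner}, some face $v_1v_2v_3$ of $D$ has all three colors. A maximal light pocket is monochromatic, so if it contains $v_i$, then $v_i$ has a neighbor outside it and is on its rim. Hence each $v_i$ has a leg. Put $x_i:=\exit(v_i)$.

For $i\ne j$, the legs of $v_i$ and $v_j$ and the edge $v_iv_j$ form a walk from $x_i$ to $x_j$. Its inner vertices are interior, and they form at most two dark and four sparse segments. While the walk repeats a vertex, delete the closed subwalk between two occurrences. The two occurrences are in different segments, so this only shortens or removes segments. The resulting path is as claimed.
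\end{proof}

\subsection{Splitting the disks}\label{sec:split}

Put $M:=24m+48$. The set $S'$ and its decomposition are built by Algorithm~\ref{alg:split}. This procedure knows $S$ and is used only in the analysis. Each current disk carries a cutting of its boundary into at most $M$ pure segments.

\begin{algorithm}[ht]
\caption{\textsc{Split-Disks}\label{alg:split}}
\textbf{Input:} A set $S\subseteq V$ and an integer $m$.\\
\textbf{Output:} A set $S'\supseteq S$ and a recursive splitting of $D_0$.
\begin{algorithmic}[1]
\STATE Let $S'\gets S$ and $F\gets V(f_0)$. Start with $D_0$, its boundary cut into three single vertices.
\WHILE{some current disk $D$ is not a face}
\STATE Let $s$ be the number of segments on the boundary of $D$.
\IF{$s\le M-2$}
\STATE Take a boundary edge $xy$ and the face $xyv$ of $D$.
\STATE If $v$ is interior, let $P$ be the path $xvy$. Otherwise let $P$ be one of the edges $xv$, $yv$ that is not on the boundary.
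\ELSE
\STATE Divide the segments into three consecutive groups of at least $\lfloor s/3\rfloor$ segments each, and obtain $x_1,x_2,x_3$ from Lemma~\ref{lem:chord}.
\STATE Renumber so that, of the three boundary paths between consecutive $x_i$, the one from $x_1$ to $x_2$ meets the most segments.
\STATE Let $P$ be the path from $x_1$ to $x_2$ given by Lemma~\ref{lem:chord}.
\STATE Add to $S'$ each of the at most two dark segments of $P$ that meets $S$.
\ENDIF
\STATE Split $D$ along $P$, and add the vertices of $P$ to $F$.
\ENDWHILE
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Throughout, $F$ is connected, contains $a$, and is the set of boundary vertices of the current disks. So Lemma~\ref{lem:chord} applies. A vertex can be added to $S'$ only at the moment when it enters $F$. Hence a boundary segment that is pure when it is drawn stays pure.

\emph{Width.} Suppose first that $s\le M-2$. If $v$ is on the boundary, then one of $xv$ and $yv$ is not a boundary edge, because $D$ is not a face. So $P$ is a chord. It splits at most one old segment and adds at most one vertex to each new boundary, or else it leaves at most $s+1$ old pieces on each side. Both new disks have at most $s+2\le M$ segments.

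Now let $s>M-2$. Let $L$ be the boundary path from $x_1$ to $x_2$ that avoids $x_3$, and let $L'$ be the other boundary path between them. The path $L$ avoids the third group, so it meets at most $2s/3+1$ segments. By its choice it meets at least $s/3$ segments. Only two of these meet $L'$, so $L'$ meets at most $2s/3+2$ segments. Both paths have inner vertices, so $P$ is not a boundary edge and is a chord.

After the update of $S'$, the dark segments of $P$ are pure. Cutting out the vertices of $S$ divides each sparse segment into at most $2m+3$ pure segments. Thus each new boundary has at most
\[
\Bigl(\frac{2M}{3}+2\Bigr)+2+4(2m+3)=M
\]
pure segments. Every split produces disks with fewer faces, so the procedure ends, and $S'$ has width at most $M$.

\emph{Components.} Each segment added to $S'$ is a path that meets $S$. This gives the second property.

\emph{Cost.} Consider one iteration, and let $X$ be the set of $t$ that lie in $I(v)$ for some vertex $v$ added to $S'$ in it. The intervals $I(v)$ along one dark segment are disjoint, so the added vertices cost at most $2|X|$, where $|X|$ denotes measure. These vertices are dark and enter $F$. By Lemma~\ref{lem:pot}, $\Phi$ drops by at least $m|X|$. Since $\Phi$ never increases and is nonnegative,
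\[
c(S'\setminus S)\le\frac2m\,\Phi(\emptyset)\le\frac8m\,\load^a_\kappa(S).\qedhere
\]
\end{proof}

\section{A PTAS for \prob{Budgeted Steiner Tree} on planar graphs}\label{sec:budget}

Theorem~\ref{thm:structure} charges nothing for the first $\kappa$ vertices in each moat. A set that is close to a shortest path therefore has small load, provided that the center is an end of that path. Different parts of the optimum need different centers, so we solve them separately. To prevent two parts from collecting the same prize, we give each part its own territory.

For vertices $x,y$ and a number $\gamma$, the \emph{zone} $Z(x,y,\gamma)$ is the set of vertices $v$ such that some connected set of cost at most $\gamma$ contains $x$, $y$ and $v$. There are $O(n^3)$ distinct zones, and Fact~\ref{fact:dw} lets us list them in polynomial time.

\begin{theorem}\label{thm:cluster}
There are integers $\kappa,\mu=O(1/\eps^2)$, depending only on $\eps$, with the following property. Every solution $T$ has a subset $K_0\ni r$ such that, after the costs of $K_0$ are set to zero, there exist a number $Y\ge0$, a set $W\subseteq V$, and $O(1/\eps)$ disjoint clusters $S_i\subseteq T$, with terminals $K_i\subseteq S_i$, centers $a_i$ and territories $Z_i$, satisfying:
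\begin{enumerate}
\item The set $K:=\bigcup_iK_i$ contains $K_0$ and has size $O(1/\eps)$. Every component of $G[S_i]$ meets $K_i$.
\item If each $R_i\supseteq K_i$ connects all pairs of $K_i$ that $S_i$ connects, then $K$ lies in one component of $G[W\cup\bigcup_iR_i]$.
\item $c(W)+\sum_ic(S_i)\le c(T)-Y$.
\item $\sum_i\load^{a_i}_\kappa(S_i)\le\mu Y$.
\item The territories are pairwise disjoint, and each is a union of zones, with $O(1/\eps)$ zones in total. Moreover $S_i\setminus K_0\subseteq Z_i$.
\item $\pi(\bigcup_iS_i)\ge(1-8\eps)\pi(T)$.
\end{enumerate}
\end{theorem}

We prove this in Sections~\ref{sec:prize} and~\ref{sec:territory}, after deriving the approximation scheme from it.

\begin{proof}[Proof of Theorem~\ref{thm:budget}]
Let $T$ be an optimal solution, and guess the largest prize $\gamma$ of a vertex of $T$. If $\gamma=0$, return $\{r\}$. Otherwise replace each prize by $\lfloor n\min(\pi(v),\gamma)/(\eps\gamma)\rfloor$. In the original units this underestimates every prize, and it lowers the prize of $T$ by at most $\eps\gamma\le\eps\OPT$. Triangulate the graph, giving the new vertices cost $B+1$ and prize zero. Put $m:=\max(4\kappa,8\mu)$ and $M:=24m+48$.

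The algorithm tries every choice of $K_0$ and of the tuples $(K_i,a_i,Z_i)$ within the size bounds of Theorem~\ref{thm:cluster}. For each choice it sets the costs of $K_0$ to zero and does the following.
\begin{enumerate}
\item For each $i$, let $\pi_i$ equal $\pi$ on $Z_i\setminus K_0$ and zero elsewhere. Compute the list of Theorem~\ref{thm:dp} for center $a_i$, terminals $K_i$, width $M$ and prizes $\pi_i$.
\item For every way of selecting one set $R_i$ from each list, treat the vertices of $\bigcup_iR_i$ as free and compute a cheapest connected set containing $K$ (Fact~\ref{fact:dw}). Its union with $\bigcup_iR_i$ is a candidate.
\end{enumerate}
Every candidate is a solution, because each component of $G[R_i]$ meets $K$. The algorithm returns the candidate of largest prize among those whose original cost is at most $B$. Its running time is $n^{O(1/\eps^2)}$.

Consider the choice that Theorem~\ref{thm:cluster} gives for $T$. Apply Theorem~\ref{thm:structure} to $S_i$ with center $a_i$. The resulting set is admissible for $K_i$ and contains $S_i$. Hence the $i$-th list has a set $R_i$ that connects all pairs of $K_i$ that $S_i$ connects, and satisfies
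\[
c(R_i)\le c(S_i)+\tfrac8m\load^{a_i}_\kappa(S_i),
\qquad
\pi_i(R_i)\ge\pi(S_i\setminus K_0).
\]
By properties 2--4, the corresponding candidate costs at most
\[
c(W)+\sum_ic(S_i)+\frac{8\mu}{m}Y\le c(T).
\]
Both the candidate and $T$ contain $K_0$, so the same inequality holds for the original costs. The candidate is thus within the budget. Since the territories are disjoint, its prize is at least
\[
\pi(K_0)+\sum_i\pi_i(R_i)\ge\pi\Bigl(\bigcup_iS_i\Bigr)\ge(1-8\eps)\pi(T).
\]
Rescaling $\eps$ completes the proof.
\end{proof}

\subsection{Giving up prizes}\label{sec:prize}

We identify $T$ with one of its spanning trees, rooted at $r$, and put $\Pi:=\pi(T)$.

\paragraph{Pieces}
Process $T$ from the leaves upwards. Whenever what remains of the subtree of a vertex has prize above $\eps\Pi$, mark that vertex and remove the subtree. At most $1/\eps$ vertices are marked. Let $K_0$ consist of these, the root, and the lowest common ancestors of all pairs of them. Then $|K_0|=O(1/\eps)$. Each component of $T-K_0$ has prize at most $\eps\Pi$ and at most two tree neighbors in $K_0$. From now on the vertices of $K_0$ cost zero.

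A component with two neighbors in $K_0$ is a \emph{bridge}, and these neighbors are its \emph{anchors}. A tree edge between two vertices of $K_0$ counts as an empty bridge. The \emph{trunk} of a bridge consists of the inner vertices of the tree path between its anchors. The remaining components are packed into \emph{bushes}, each attached to a single anchor and of prize at most $2\eps\Pi$. Packing greedily, all but one of the bushes at each anchor have prize above $\eps\Pi$. Bridges and bushes are called \emph{pieces}. Their number is at most some $q=O(1/\eps)$ that depends only on $\eps$.

\paragraph{Savings}
Let $\X$ be a family of at most three pieces. A set $W'\subseteq V$ is a \emph{repair} for $\X$ if $K_0$ lies in one component of the following graph: $G[K_0\cup W']$, together with an edge between the anchors of every bridge not in $\X$. The \emph{saving} of the repair is $c(\bigcup\X)-c(W')$.

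Let $Y$ be the largest saving of any repair for any $\X$, and let $\X^*$ and $W^*$ attain it. The empty family shows that $Y\ge0$.

\begin{lemma}\label{lem:pieces}
Every bush costs at most $Y$. In every bridge $\sigma$, the vertices off the trunk cost at most $Y$ in total, and $\load^a_1(\sigma)\le Y$ for an anchor $a$ of $\sigma$.
\end{lemma}
\begin{proof}
The empty set is a repair for a bush, and the trunk is a repair for a bridge. This gives the first two claims.

Let $a,b$ be the anchors of $\sigma$, and measure heights from $a$. A cheapest path from $a$ to $b$ is a repair for $\{\sigma\}$, so $c(\sigma)-h(b)\le Y$. For $0<t\le h(b)$, the first vertex outside $A_t$ on the tree path from $a$ to $b$ is in the moat at $t$. It has positive cost, so it is not $b$, and it belongs to $\sigma$. Hence $\nu_\sigma(t)\ge1$ on $(0,h(b)]$, and
\[
\load^a_1(\sigma)=c(\sigma)-\int_0^\infty\min(\nu_\sigma(t),1)\,dt\le c(\sigma)-h(b)\le Y.\qedhere
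\]
\end{proof}

\paragraph{Buffers}
Put $J:=\lceil1/\eps\rceil$. Scan the trunk of each bridge $\sigma$ from one anchor, and repeatedly cut off a shortest initial part of cost above $Y$. Such a part, together with the branches hanging from it, is a \emph{block}. The trunk vertices left over at the end cost at most $Y$.

If $\sigma$ has fewer than $2J$ blocks, it is \emph{short}. Otherwise choose a block of least prize among the first $J$, and another among the last $J$. These two are the \emph{buffers} of $\sigma$, and each has prize at most $\eps\pi(\sigma)$. Removing them divides $\sigma$ into a \emph{head}, a \emph{middle} and a \emph{tail}, any of which may be empty.

The nonempty bushes, short bridges, heads, middles and tails are called \emph{fragments}. There are at most $3q$ of them. Both \emph{ends} of a bush are its anchor. The ends of any other fragment are its first and last trunk vertices. A fragment together with its ends is connected, and every tree edge leaving the fragment is incident with an end.

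\begin{lemma}\label{lem:small}
Every fragment other than a middle costs at most $(2J+1)Y$ after the deletion of at most $2J$ vertices.
\end{lemma}
\begin{proof}
For a bush this follows from Lemma~\ref{lem:pieces}. Any other such fragment consists of at most $2J-1$ blocks and possibly the leftover part. Delete the last trunk vertex of each block. The remaining trunk vertices cost at most $2JY$, and the branches cost at most $Y$ by Lemma~\ref{lem:pieces}.
\end{proof}

\subsection{Separating the clusters}\label{sec:territory}

The components of the forest obtained from $T$ by deleting all buffers are called \emph{groups}. A group is either a middle, or a union of vertices of $K_0$ and at most $2q$ fragments that are not middles. For a fragment $\varphi$ with ends $x,y$, put $Z(\varphi):=Z(x,y,c(\varphi))$. Then $\varphi\subseteq Z(\varphi)$.

\begin{lemma}\label{lem:disjoint}
If $\varphi$ and $\varphi'$ are fragments in different groups, then $Z(\varphi)\cap Z(\varphi')=\emptyset$.
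\end{lemma}
\begin{proof}
The tree path between $\varphi$ and $\varphi'$ passes through a buffer $\beta$. The forest $T-\beta$ has two components, one containing $\varphi$ and the other containing $\varphi'$.

Suppose that $v$ lies in both zones. Then there is a connected set $\psi$, containing $v$ and the ends of $\varphi$, with $c(\psi)\le c(\varphi)$. Define $\psi'$ likewise for $\varphi'$. Replace $\varphi$ by $\psi$ and $\varphi'$ by $\psi'$ in $T-\beta$. Each of the two components stays connected, and they now share $v$.

Let $\X$ consist of the at most three pieces containing $\varphi$, $\varphi'$ and $\beta$. The other pieces were attached only at their anchors, so
\[
W':=\Bigl(\bigcup\X\setminus(\varphi\cup\varphi'\cup\beta)\Bigr)\cup\psi\cup\psi'
\]
is a repair for $\X$. Its saving is at least $c(\beta)>Y$, contrary to the choice of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
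Say that a piece, and each fragment or buffer in it, \emph{survives} if the piece is not in $\X^*$. The clusters $S_i$ are the nonempty sets obtained from the groups by deleting $\bigcup\X^*$. Let $K_i$ consist of $S_i\cap K_0$ and the ends of the surviving fragments in $S_i$. Let $Z_i$ be the union of the zones of these fragments. The center $a_i$ is an anchor of the bridge if $S_i$ is a middle, and is $r$ otherwise. Finally, let $W$ be the union of $W^*$ and the surviving buffers.

Property 1 holds because every vertex of $S_i$ lies in $K_0$ or in a surviving fragment, and such a fragment is connected to its ends within $S_i$.

For property 2, the two ends of each surviving fragment are connected in the corresponding $R_i$. A surviving bridge is a chain of fragments and buffers, attached to one another and to the anchors by tree edges, and the fragments are attached only at their ends. So its anchors and its terminals lie in one component of $G[W\cup\bigcup_iR_i]$. Since $W^*$ is a repair for $\X^*$, all of $K$ lies in one component.

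Property 3 follows from
\[
c(W)+\sum_ic(S_i)\le c(W^*)+c(T)-c\Bigl(\bigcup\X^*\Bigr)=c(T)-Y .
\]

For property 4, put $\kappa:=4qJ$ and $\mu:=3q(2J+1)$. Load does not increase when we pass to a subset or raise $\kappa$, so a middle has load at most $Y$ by Lemma~\ref{lem:pieces}. For any set $S$ and any $H$ with $|H|\le\kappa$, we have $(\nu_S-\kappa)^+\le\nu_{S\setminus H}$, and hence $\load^a_\kappa(S)\le c(S\setminus H)$. By Lemma~\ref{lem:small}, any other cluster therefore has load at most $(2J+1)Y$ times the number of its fragments. Summing over the at most $3q$ fragments gives the bound.

Property 5 follows from Lemma~\ref{lem:disjoint} and $\varphi\subseteq Z(\varphi)$. For property 6, the pieces of $\X^*$ have prize at most $6\eps\Pi$, and the buffers have prize at most $2\eps\Pi$.
\end{proof}

\appendix

\section{Basic definitions and facts}\label{app:facts}

A vertex set is \emph{connected} if it induces a connected subgraph. It \emph{connects} two of its vertices if they lie in one component of that subgraph. A \emph{triangulation} is a graph embedded in the sphere so that every face is a triangle. Loops and parallel edges play no role once edge costs have been moved to vertices, and graphs with fewer than three vertices are solved directly.

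\begin{fact}\label{fact:tri}
Every simple planar graph on $n\ge3$ vertices is an induced subgraph of a simple triangulation on $O(n)$ vertices, which can be computed in polynomial time.
\end{fact}
To see this, add edges to obtain a simple triangulation and subdivide each added edge. Then put a new vertex in every face and join it to all vertices of that face.

\begin{fact}[planar duality]\label{fact:bond}
If $C$ and $V\setminus C$ are nonempty connected sets in a plane graph, then the edges between them are dual to a simple cycle. This cycle can be drawn as a simple closed curve that separates $C$ from $V\setminus C$, crosses each of these edges once, and meets nothing else of the graph.
\end{fact}

\begin{fact}[Sperner's lemma]\label{fact:sperner}
Divide the boundary vertices of a triangulated disk into three nonempty paths, colored $1$, $2$ and $3$. For every coloring of the interior vertices with these colors, some face of the disk has all three colors.
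\end{fact}

\begin{fact}[\cite{DS65}]\label{fact:ds}
A sequence over $s\ge1$ symbols, with no two consecutive entries equal and no subsequence $u,v,u,v$ with $u\ne v$, has length at most $2s-1$.
\end{fact}

\begin{fact}[\cite{DW71}]\label{fact:dw}
In a graph with nonnegative vertex costs, a cheapest connected set containing $j$ given vertices can be found in time $3^jn^{O(1)}$.
\end{fact}
For vertex costs, run the Dreyfus--Wagner recurrence for arborescences, giving each arc that enters $v$ the cost $c(v)$.

\section{Optimizing over sets of bounded width}\label{app:dp}

\begin{proof}[Proof of Theorem~\ref{thm:dp}]
A dynamic programming state is a triple $(D,X,\mathcal P)$, where
\begin{itemize}
\item $D$ is a disk and $X$ is a set of its boundary vertices, such that the boundary can be cut into at most $M$ segments that are pure for $X$, and $X$ contains all terminals on the boundary;
\item $\mathcal P$ is a partition of the \emph{items}, which are the terminals in $D$ and the at most $M$ components of $X$ along the boundary cycle.
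\end{itemize}
There are $n^{O(1)}$ segments, so there are $n^{O(M+|K|)}$ states, and they can be enumerated in that time.

A \emph{partial solution} for the state is a set $R$ of vertices of $D$ that contains the terminals in $D$ and meets the boundary exactly in $X$. We require that, using only the edges of $D$, every component of $R$ contain an item, and that these components induce the partition $\mathcal P$. The cost and prize of a partial solution are summed over its interior vertices.

For each state we store at most $nU+1$ partial solutions. If the costs are the bounded integers, we keep one of largest prize for each cost. Otherwise we keep one of least cost for each prize. Disks are processed in increasing order of their number of faces.

\begin{description}
\item[Single face] There are no interior vertices, so $R=X$ is the only possibility, and it determines $\mathcal P$.
\item[Splitting by a chord] For a state $(D,X,\mathcal P)$, consider all pairs of states $(D_1,X_1,\mathcal P_1)$ and $(D_2,X_2,\mathcal P_2)$ such that a chord splits $D$ into $D_1$ and $D_2$, the sets $X_1$ and $X_2$ agree on the chord, and $X$ is the part of $X_1\cup X_2$ on the boundary of $D$. Merge the classes of $\mathcal P_1$ and $\mathcal P_2$ that share a vertex. Accept the pair if every merged class contains a terminal or a vertex of $X$, and the merged classes induce $\mathcal P$. For each accepted pair, form all unions of stored partial solutions.
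\end{description}

The disks $D_1$ and $D_2$ meet only in the chord, so the merged classes describe exactly the components of such a union. Hence the union is a partial solution for $(D,X,\mathcal P)$. Its cost is the sum of the two costs and the cost of the inner vertices of the chord that lie in $X_1$. The same holds for its prize. The added terms depend only on the states, so replacing a partial solution by a stored one that is no worse can only improve the union.

The disk $D_0$ contains every vertex and edge of $G$. We output the stored sets of those states on $D_0$ in which every class contains a terminal, now counting the three boundary vertices as well. For each partition of $K$ we prune the output to $nU+1$ sets by the same rule as before. All these sets are admissible by construction.

Conversely, let $S$ be admissible, and take a recursive splitting that witnesses its width. For each disk $D$ of the splitting, every component of $S$ within $D$ contains a terminal or reaches the boundary. So the restriction of $S$ to $D$ is a partial solution for some state, and the states of the two halves of $D$ form an accepted pair. By induction, the table of that state holds a partial solution of no larger cost and no smaller prize. For $D=D_0$ this is the claim of the theorem.
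\end{proof}

\end{document}
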